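# Euclidean Minimum Spanning Trees in Three Dimensions in $O(n^{1+\varepsilon})$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Euclidean minimum spanning tree of $n$ points in the plane can be found in $O(n\log n)$ time. In $\mathbb R^3$, the exponent of the best running time has been $4/3$ since 1991, both for this problem and for the bichromatic closest pair problem, and it has been conjectured to be optimal. We solve both problems in $\mathbb R^3$ in $O(n^{1+\varepsilon})$ expected time for any fixed $\varepsilon>0$. The algorithms are exact and accept arbitrary real coordinates. They rest on a deterministic data structure, built in $O(n^{1+\varepsilon})$ time, that decides in $O(n^{\varepsilon})$ time whether a query ball of a fixed radius contains an input point.

## 1 Introduction

Connecting a set of points by a shortest tree is a basic step in clustering and network design. A *Euclidean minimum spanning tree* (EMST) of $n$ points in $\mathbb R^d$ is a spanning tree of minimum total edge length. The *bichromatic closest pair* (BCP) problem asks for the closest red–blue pair among $n$ red and blue points. The two problems have essentially the same complexity in every fixed dimension [1, 14].

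Shamos and Hoey [19] computed a planar EMST in $O(n\log n)$ time. Their approach does not carry over to $\mathbb R^3$, where a Voronoi diagram can have quadratic size. Yao [20] obtained a running time of $O((n\log n)^{1.8})$ in $\mathbb R^3$. Agarwal, Edelsbrunner, Schwarzkopf and Welzl [1] lowered it to $O((n\log n)^{4/3})$ expected time in 1991. Three decades later, Chan and Zheng [5] removed the logarithmic factors. Their $O(n^{4/3})$ expected bound is the best that we know of. Whether an EMST in $\mathbb R^d$ can be computed in time close to $n\log n$ is Problem 5 of The Open Problems Project [8].

There have been reasons to expect a negative answer. Erickson proved an $\Omega(n^{4/3})$ lower bound for Hopcroft's point–line incidence problem in a restricted model [11], and he related that problem to EMST and BCP in higher dimensions [10]. Gan and Tao [12] based the hardness of three-dimensional DBSCAN clustering on the conjecture that $\Omega(n^{4/3})$ time is needed to decide whether any of $n$ unit balls in $\mathbb R^3$ contains any of $n$ points. The known data structures for this test agree with the conjecture. They use roughly $n^2$ space for logarithmic query time [7], or near-linear space for roughly $\sqrt n$ query time [16].

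We refute the conjecture. For any fixed $\varepsilon>0$, we answer fixed-radius emptiness queries in $\mathbb R^3$ in $O(n^\varepsilon)$ time after $O(n^{1+\varepsilon})$ preprocessing. Consequently, a BCP, an EMST, and the Hausdorff distance of two point sets in $\mathbb R^3$ can be computed in $O(n^{1+\varepsilon})$ expected time. This answers the case $d=3$ of Problem 5 up to a factor $n^\varepsilon$. We work on the real RAM with arithmetic, comparisons and square roots.

Our plan resembles the subquadratic Fréchet distance algorithm of Cheng and Huang [6], which Chan and Hair [4] have since improved. Cheng and Huang describe each box of a table by a *signature*, regarding one block of the input as coefficients and the other as variables. They prove that few signatures occur. They then add a second level of batching so that work is shared among boxes. In Section 6.1, we apply their grouping by sign conditions to the table of red–blue pairs.

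Our plan needs two new ingredients. The first is a sharper count. The general bound on sign conditions reduces each recursive step to a table of constant size, but it is too weak to give a saving. We prove a near-linear bound on the number of substantially different signatures of unit balls. The second is a batching procedure that converts this bound into a small family of subproblems shared by all queries. The saving recurs at every level of the recursion, so it is polynomial.

Several other ideas are borrowed. Recursing on the points that conflict with a sample goes back to Clarkson [7] and Haussler and Welzl [13]. Our shared subproblems resemble the containers of Dutta, Ghosh and Moran [9]. Section 5.2 uses min-wise sampling [2], and Section 6.4 uses the familiar random-order reduction from optimization to decision [3]. The fourth-order quantity in Lemma 4 is a discrete relative of the Ma–Trudinger–Wang curvature in optimal transport [15].

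## 2 Background

We write $x(a),y(a),z(a)$ for the coordinates of a point or vector $a$, and we call the $xy$-plane horizontal. The symbol $\log$ denotes the base-2 logarithm, and $H_r=\sum_{i\le r}1/i$.

### 2.1 Unit balls

Let $e=(0,0,1)$. The *red window* $W_R$ and the *blue window* $W_B$ are the closed balls of radius $1/100$ around the origin and $e$, respectively. Thus
$$\|(b-p)-e\|\le 1/50\qquad\text{for all }p\in W_R,\ b\in W_B. \tag{1}$$
Let $F(p,b)=\|p-b\|^2-1$. We say that $p$ and $b$ *see* each other if $F(p,b)<0$. Expanding the squares gives
$$F(p',b')-F(p',b)-F(p,b')+F(p,b)=-2\langle p'-p,\;b'-b\rangle. \tag{2}$$

Two points $a,a'$ in one window are *incomparable* if each sees a point of the opposite window that the other does not see. These two witnesses lie on opposite sides of the bisector of $a$ and $a'$. So the bisector contains a point $c$ of the opposite window, and $a-a'$ is orthogonal to $(a+a')/2-c$. By (1), we obtain the following.

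**Lemma 1.** *If $a$ and $a'$ are incomparable, then $|z(a-a')|\le\|a-a'\|/50$.*

Let $\omega=1/500$ and $Q=[-\omega,\omega]^2$. Take a point $b$ within distance $\omega$ of $e$, with horizontal projection $\bar b$. Over $Q$, the lower half of the unit sphere around $b$ is the graph of
$$f_b(\pi)=z(b)+g(\pi-\bar b),\qquad g(v)=-\sqrt{1-\|v\|^2}.$$
As $\|\pi-\bar b\|^2\le8\omega^2$, we have $|f_b|\le2\omega$, so the graph lies in $W_R$. A point $(\pi,h)\in W_R$ with $\pi\in Q$ has distance less than, equal to, or greater than 1 from $b$ according as $h$ is greater than, equal to, or less than $f_b(\pi)$.

For $\|v\|^2\le8\omega^2$, the Hessian of $g$ has diagonal entries at least 1 and off-diagonal entries of absolute value less than 1. Take a second such point $s$, and integrate the Hessian from $\pi-\bar s$ to $\pi-\bar b$. If $|x(s-b)|\le|y(s-b)|$, the $y$-derivative of $f_b-f_s$ has the sign of $y(s-b)$ throughout $Q$. The other case is symmetric.

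**Lemma 2.** *For any $b,s$ within distance $\omega$ of $e$, there is a horizontal coordinate axis such that $f_b-f_s$ is monotone on every segment in $Q$ parallel to it.*

### 2.2 Known tools

**Theorem 1 ([18]).** *A set of $N$ quadratic polynomials in three real variables realizes $O(N^3)$ sign vectors.*

**Theorem 2 ([13, 17]).** *Let $K\ge2$ be a constant. Given a set $B$ of $n$ points in $\mathbb R^3$, one can deterministically compute in $O(n)$ time a subset $S$ of size $O(K\log K)$ such that every open ball disjoint from $S$ contains at most $n/K$ points of $B$.*

**Theorem 3 ([1]).** *If BCP in $\mathbb R^3$ can be solved in $O(n^c)$ expected time for a constant $c>1$, then an EMST in $\mathbb R^3$ can be computed in $O(n^c\log^3n)$ expected time.*

## 3 Overview of the data structure

After a routine reduction, the input points are blue, they lie near $e$, and the queries lie near the origin. The data structure is a tree in which each node stores a subset of the blue points.

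A node with $n$ points first tests the query against a sample of constant size. If the test fails, any blue point in the query ball either belongs to one of four short lists or is seen by one of four *delegates*. The delegates come from a fixed set of constant size, and each sees at most $n/K$ blue points. We cannot afford one child per delegate, because the sets that they see have too large a total size.

Instead, we cover these sets by shared subsets of two kinds. A *block* is a spatial cluster of blue points. A set that cannot be covered by a few blocks contains points at many different distance scales. Choosing one point per scale gives a signature of the delegate. Section 4 shows that only near-linearly many signatures can be substantially different. Section 5 deduces that the parts not covered by blocks overlap heavily, and it groups them into *batches* of near-linear total size. The children of a node are its lists, blocks and batches. Section 6 assembles the tree.

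## 4 Signatures

### 4.1 Chains and separated families

A *chain* of length $t$ is a sequence $A_1,\dots,A_t$ of subsets of $W_B$ that satisfies the following conditions after a suitable rotation and translation of the horizontal coordinates.

- Every point $b$ of these sets has $y(b)>0$ and $|x(b)|\le y(b)/2$.
- If $b\in A_i$, $b'\in A_j$ and $i<j$, then $y(b')\ge50\,y(b)$.

We use these coordinates throughout Section 4. The change does not affect (1), (2) or Lemma 1. Points $b,b'$ in different sets of the chain satisfy $|x(b-b')|\le|y(b-b')|$. If they are also incomparable, Lemma 1 gives $\|b-b'\|\le3|y(b-b')|$.

A *signature* of $p\in W_R$ is a tuple $(b_1(p),\dots,b_t(p))\in A_1\times\dots\times A_t$ of points seen by $p$. A family of points of $W_R$, each with one signature, is *$L$-separated* if no member sees more than $L$ entries of the signature of another member.

Suppose that $t\ge2L+2$, and take two members $p,p'$ of such a family. We can choose an entry $b$ of the signature of $p$ that $p'$ does not see, and an entry $b'$ of the signature of $p'$ that $p$ does not see. Either one can be taken from the first $L+1$ positions, with the other taken from the last $L+1$. So we can prescribe the sign of $y(b'-b)$.

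Let $u=p'-p$ and $v=b'-b$, and arrange that $y(u)y(v)\le0$. Both pairs are incomparable, and (2) gives $\langle u,v\rangle>0$. Hence
$$|y(u)||y(v)|\le|x(u)||x(v)|+|z(u)||z(v)|\le\Big(|x(u)|+\tfrac{3}{2500}\|u\|\Big)|y(v)|.$$
It follows that $\|u\|\le2|x(u)|+(\frac3{2500}+\frac1{50})\|u\|$.

**Lemma 3.** *Incomparable points $b,b'$ in different sets of a chain satisfy $\|b-b'\|\le3|y(b-b')|$. If $t\ge2L+2$, any two members $p,p'$ of an $L$-separated family satisfy $0<\|p-p'\|\le3|x(p-p')|$.*

### 4.2 A forbidden configuration

We need two estimates on three red and three blue points. They are proved in Appendix A.

**Lemma 4.** *Let $p_1,p_2,p_3\in W_R$ have strictly monotone $x$-coordinates, and let $b_1,b_2,b_3\in W_B$ have strictly increasing $y$-coordinates. Let $X_{ij}=|x(p_i-p_j)|$, $Y_{ij}=|y(b_i-b_j)|$ and $F_{ij}=F(p_i,b_j)$. Assume that $\|p_i-p_2\|\le3X_{i2}$ and $\|b_i-b_2\|\le3Y_{i2}$ for $i\in\{1,3\}$.*

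*(i) If $F_{12},F_{32},F_{21},F_{23}$ are negative and the other five values are nonnegative, then $F_{22}\le50\,X_{12}X_{23}Y_{12}Y_{23}$.*

*(ii) If $F_{12},F_{32},F_{21},F_{23}$ are nonnegative and $F_{11},F_{13},F_{22},F_{33}$ are negative, then $F_{31}\ge\frac15X_{13}X_{23}Y_{12}Y_{13}$.*

Consider an $L$-separated family. An index is *principal* if it is a multiple of $2L+2$. Four members $p,p^\circ,p',p''$ form a *tight sequence* if their $x$-coordinates are strictly monotone and
$$|x(p''-p')|\le|x(p'-p^\circ)|.$$

Take a tight sequence and principal indices $j<i$. Let $b=b_j(p)$ and $b^*=b_i(p)$. Suppose that $p'$ sees $b^*$, that $p''$ sees $b$, and that $p^\circ$ sees neither. We derive a contradiction.

At least $2L+1$ indices lie below $j$, and at least $2L+1$ lie strictly between $j$ and $i$. By separation, we can therefore choose:

- an entry $b^\circ$ of the signature of $p^\circ$, with index strictly between $j$ and $i$, seen by neither $p$ nor $p'$;
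- entries $b^-,b^+$ of the signature of $p'$, with indices below $j$ and strictly between $j$ and $i$, respectively, seen by neither $p$ nor $p''$.

The points $p$ and $p^\circ$ witness that $b^\circ$ is incomparable with both $b$ and $b^*$. By Lemma 3, we may apply Lemma 4(ii) to $(p,p^\circ,p')$ and $(b,b^\circ,b^*)$. This gives
$$F(p',b)\ge\tfrac15\,|x(p'-p)|\,|x(p'-p^\circ)|\;y(b^\circ-b)\;y(b^*-b)>0.$$
So $p'$ does not see $b$. Then $p$ and $p'$ witness that $b$ is incomparable with both $b^-$ and $b^+$. Applying Lemma 4(i) to $(p,p',p'')$ and $(b^-,b,b^+)$ gives
$$F(p',b)\le50\,|x(p'-p)|\,|x(p''-p')|\;y(b-b^-)\;y(b^+-b).$$
The chain conditions imply $y(b^\circ-b)\ge49\,y(b-b^-)$ and $y(b^*-b)\ge49\,y(b^+-b)$. Since the sequence is tight and $49^2/5>50$, the two bounds are incompatible.

**Lemma 5.** *An $L$-separated family has no tight sequence $p,p^\circ,p',p''$ and principal indices $j<i$ such that $p'$ sees $b_i(p)$, $p''$ sees $b_j(p)$, and $p^\circ$ sees neither.*

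### 4.3 Counting signatures

Let $k>32$ be an integer, and let $t=(2L+2)(L+1)k^4$. There are $(L+1)k^4$ principal indices. Take an $L$-separated family of $N\ge1$ members whose signatures use at most $D$ distinct points in total.

Keep $k^h$ members, where $h=\lfloor\log_kN\rfloor$. Their $x$-coordinates are distinct by Lemma 3. Place them in sorted order at the leaves of a complete $k$-ary tree, and identify each node with the set of members below it.

Fix an internal node. A quadruple $(C,C^\circ,C',C'')$ of its children is *tight* if every choice of one member from each is a tight sequence. A blue point *occurs* in a child if it is an entry of the signature of a member of that child. For $p\in C$ and a principal index $j$, the pair $(p,j)$ is *exceptional* at this node if $b_j(p)$ occurs in both $C'$ and $C''$ for some tight quadruple $(C,C^\circ,C',C'')$. We make two observations.

First, each $p$ has at most $(L+1)k^3$ exceptional indices. Otherwise a single tight quadruple accounts for at least $L+2$ of them. Pick any $p^\circ\in C^\circ$. For two of these indices $j<i$, it sees neither $b_j(p)$ nor $b_i(p)$. Some $p'\in C'$ sees $b_i(p)$, and some $p''\in C''$ sees $b_j(p)$. This contradicts Lemma 5.

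Second, for each blue point $b$, at most seven children contain a member $p$ that has a non-exceptional principal index $j$ with $b_j(p)=b$. Suppose that $C_1,\dots,C_8$ are such children, in sorted order. If the $x$-extent of $C_5\cup C_6$ is at most that of $C_3\cup C_4$, then $(C_1,C_2,C_5,C_6)$ is tight. Otherwise $(C_8,C_7,C_4,C_3)$ is tight. As $b$ occurs in all eight children, the pair in $C_1$ or the pair in $C_8$ is exceptional, a contradiction.

Now choose a leaf $p$ and a principal index $j$ independently and uniformly, and let $b=b_j(p)$. Let $Z_1,\dots,Z_h$ be the child choices on the path to $p$. Let $I_\ell$ indicate that $(p,j)$ is exceptional at the node reached by $Z_{<\ell}$. The first observation gives $\Pr[I_\ell=1]\le1/k$. By the second, $Z_\ell$ has at most seven possible values given $Z_{<\ell}$, $b$ and $I_\ell=0$. Writing $\mathbf H$ for Shannon entropy, we get
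$$\mathbf H(Z_\ell\mid Z_{<\ell},b)\le \mathbf H(I_\ell)+\log7+\frac{\log k}{k}\le5.$$
The chain rule yields
$$h\log k=\mathbf H(p)\le\mathbf H(b)+\mathbf H(p\mid b)\le\log D+5h.$$
Therefore $N\le k^{h+1}\le k\,D^{1/(1-5/\log k)}$. The exponent tends to 1 as $k$ grows.

**Lemma 6.** *For every $L\ge0$ and $\delta>0$, there are constants $t>L$ and $c$ with the following property. On a chain of length $t$, an $L$-separated family whose signatures use at most $D$ distinct points has at most $cD^{1+\delta}$ members.*

## 5 Batch processing

Throughout this section, $V\subset W_B$ is a set of at most $r$ points with distinct horizontal projections. The parameter $r$ is sufficiently large in terms of all the constants involved. We only prove that certain subsets exist. The algorithm will find them by exhaustive search, with $r$ constant.

### 5.1 Blocks

In this subsection, we identify the points of $V$ with their horizontal projections. Fix constants $t$ and $M$, and let $m=\lceil r/M\rceil\ge2$.

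Start with $V_1=V$. While $|V_i|\ge m$, let $D_i$ be a smallest closed disk that is centered at a point of $V_i$ and contains at least $m$ points of $V_i$. Let $c_i$ be its center and $\rho_i>0$ its radius. Delete exactly $m$ of these points to obtain $V_{i+1}$. There are at most $M$ rounds.

The *block* $E_i$ consists of the points of $V_i$ within distance $1001\rho_i$ of $c_i$. The points left at the end form one more block $E_0$. A set of diameter less than $\rho_i$ contains fewer than $m$ points of $V_i$. So every block has at most $c_0r/M$ points, for an absolute constant $c_0$.

We also define a family $\mathcal K$ of chains. Choose a center $o$ among the $c_i$, one of eight fixed sectors of angle $\pi/4$ with apex $o$, and values $h_1<\dots<h_t$ among the numbers $\|o-c_i\|+\rho_i$. Put $h_0=0$. Let $A_j$ consist of the points $b\in V\setminus\{o\}$ in the sector with
$$99h_{j-1}\le\|b-o\|\le h_j.$$
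This is a chain, with origin $o$ and with the $y$-axis bisecting the sector. There are at most $8M^{t+1}$ such chains.

Take any $U\subseteq V$. We try to cover it by blocks. Remove $E_0$ from $U$. Then repeatedly pick a remaining point that was deleted in the earliest round $i$, call it $a_i$, and remove $E_i$ from $U$. The rounds picked are increasing, and
$$a_i\in D_i,\qquad\|a_l-c_i\|>1001\rho_i\quad\text{for all picked }i<l. \tag{3}$$
We show that if many rounds are picked, then $U$ meets every set of some chain in $\mathcal K$.

Let $I$ be a set of at least two picked rounds, and let $\Delta$ be the diameter of $\{a_i:i\in I\}$. By (3), $\rho_i<\Delta/1000$ for every $i\in I$ other than $\max I$. Cover the points $a_i$ by a constant number of sets of diameter $\Delta/1000$. One of them yields a subset $I'\subseteq I\setminus\{\max I\}$ of size $\Omega(|I|)$ for which $\bigcup_{i\in I'}D_i$ has diameter at most $\Delta/200$. Some $a_l$ with $l\in I$ is at distance at least $\Delta/2-\Delta/200=99\Delta/200$ from this union. Record $a_l$, and continue with $I'$.

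If the number of picked rounds exceeds a constant that depends only on $t$, we can perform $8t$ such steps and end with a nonempty set. Let $o$ be the center of one of its disks. If $a_l$ is recorded before $a_{l'}$, then both $o$ and $D_{l'}$ lie in the union from which $a_l$ is far. Hence
$$\|a_l-o\|\ge99\,(\|o-c_{l'}\|+\rho_{l'}).$$
Also, $0<\|a_l-o\|\le\|o-c_l\|+\rho_l$ for every recorded point. Some $t$ of the recorded points lie in one sector. In reverse order of recording, they belong to the sets $A_1,\dots,A_t$ of a chain in $\mathcal K$.

**Lemma 7.** *For every $t$, there is a constant $T$ such that the following holds for every $M$. There are at most $M+1$ blocks, each of size at most $c_0r/M$, and a family $\mathcal K$ of at most $8M^{t+1}$ chains of length $t$, such that every $U\subseteq V$ is covered by $T$ blocks or meets every set of some chain in $\mathcal K$.*

### 5.2 From signatures to sets

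A *$t$-system* consists of a chain $A_1,\dots,A_t$ and at most $r$ *rows*. A row is a point $p\in W_R$ together with nonempty *pieces* $U_j(p)\subseteq V\cap A_j$ for $j\le t$, all of whose points are seen by $p$. Different rows may use the same point of $W_R$.

Fix constants $t'$, $\gamma>0$ and $\delta>0$. A row $p'$ *captures* a row $p$ if, for at least $t'$ indices $j$, it sees at least an $r^{-\gamma}$ fraction of $U_j(p)$.

Let $\ell=\lceil3/\gamma\rceil$ and $L=t'+\ell$. Take $t$ from Lemma 6 for $L$ and $\delta/2$. Consider a $t$-system in which no row captures another and every piece has at least $\mu$ points, where $1\le\mu\le r$.

Order $V$ uniformly at random, and let $b_j(p)$ be the first point of $U_j(p)$. The pieces of a row are disjoint, so these points are independent and uniform in their pieces. For another row $p'$, fewer than $t'$ indices have probability at least $r^{-\gamma}$ that $p'$ sees $b_j(p)$. Thus $p'$ sees more than $L$ of them with probability at most $2^tr^{-\gamma\ell}\le2^tr^{-3}$. Moreover, a given piece avoids the first $\lceil2(r/\mu)\ln r\rceil$ points of the order with probability at most $r^{-2}$.

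There are at most $r^2$ pairs of rows and at most $tr$ pieces. So some order produces an $L$-separated family whose signatures use at most $3(r/\mu)\ln r$ points. By Lemma 6, the number of rows is at most $c\,(3(r/\mu)\ln r)^{1+\delta/2}\le r^{1+\delta}/\mu$.

**Lemma 8.** *For all $t'$, $\gamma>0$ and $\delta>0$, there is $t\ge t'$ with the following property. If no row of a $t$-system captures another and all pieces have size at least $\mu\ge1$, then the system has at most $r^{1+\delta}/\mu$ rows.*

### 5.3 Finding one batch

A *batch* of a system is a nonempty set $G\subseteq V$ that is entirely seen by one of the rows. It *$\gamma$-serves* a row if it contains at least an $r^{-\gamma}$ fraction of one of that row's pieces. We want a batch that serves a number of rows nearly proportional to its size.

Fix $\delta\in(0,1)$. We prove the following statement by induction on the integer $d\ge0$.

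> For every $\gamma>0$, there is $t$ such that every $t$-system with $N$ rows, $1\le N\le r^{d\delta}$, has a batch $G$ that $\gamma$-serves at least $N|G|/r^{1+3\delta+\gamma}$ rows.

If some piece has size at most $\mu=r^{1+3\delta}/N$, we take it as $G$. It serves its own row, which suffices. This settles $d=0$, and for $d\ge1$ we may assume that all pieces are larger than $\mu$.

Let $t'$ be given by the induction hypothesis for $d-1$ and $\gamma/4$. Define capturing with $t'$ and $\gamma/4$, and take $t$ from Lemma 8. Any set of rows in which no row captures another has size at most $Nr^{-2\delta}$. By Turán's theorem, among any $N/2$ or more rows, some row captures at least $r^{2\delta}/4-1/2$ others.

Let $g=\lceil r^\delta\rceil$. Since $r$ is large, $g$ of these rows are captured on the same set $J$ of $t'$ indices. We call them a *team*, and we call the capturing row its *leader*. Remove teams one at a time until fewer than $N/2$ rows remain. Keep the teams with the most frequent set $J$. Their number $N'$ satisfies
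$$\frac{N}{2^{t+1}g}\le N'\le\frac Ng\le r^{(d-1)\delta}.$$

We turn each kept team into one row of a $t'$-system on the chain $(A_j)_{j\in J}$. Its point is that of the leader. For $j\in J$ and each $b\in V$ seen by the leader, define
$$\nu_j(b)=\frac1g\sum_{p\text{ in the team}}\frac{\mathbf 1[b\in U_j(p)]}{|U_j(p)|}.$$
These weights sum to at least $r^{-\gamma/4}$. So for some $i$, the $i$th largest weight is at least $r^{-\gamma/4}/(iH_r)$. The $i$ points of largest weight form the $j$th piece of the new row.

By induction, the new system has a batch $G$ that $(\gamma/4)$-serves at least $N'|G|/r^{1+3\delta+\gamma/4}$ teams. It is also a batch of the original system. Each served team has an index $j$ with
$$\sum_{b\in G}\nu_j(b)\ge\lambda:=r^{-\gamma/2}/H_r,$$
where $\nu_j$ is zero on points that the leader does not see. Thus the average of $|G\cap U_j(p)|/|U_j(p)|$ over the team is at least $\lambda$. This fraction is then at least $\lambda/2\ge r^{-\gamma}$ for at least $g\lambda/2$ rows of the team. The teams are disjoint, so the number of rows that $G$ $\gamma$-serves is at least
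$$\frac{N|G|}{2^{t+2}H_r\,r^{1+3\delta+3\gamma/4}}\ge\frac{N|G|}{r^{1+3\delta+\gamma}}.$$
This completes the induction. Taking $\delta=\gamma=\beta/4$ and $d=\lceil1/\delta\rceil$ gives the form that we need.

**Lemma 9.** *For every $\beta\in(0,1)$, there is $t$ such that every $t$-system with $N\ge1$ rows has a batch $G$ that $\beta$-serves at least $N|G|/r^{1+\beta}$ rows.*

### 5.4 Covering all balls

Let $P\subset W_R$ have at most $r$ points, and fix $\gamma\in(0,1)$. Take $t$ from Lemma 9 for $\beta=\gamma/3$. Take $T$, the blocks and $\mathcal K$ from Lemma 7.

For each $p\in P$, we maintain a set $U(p)$, initially the points of $V$ seen by $p$. We call $p$ *active* if $U(p)$ cannot be covered by $T$ blocks. Suppose that $N>0$ points are active. For at least $N/|\mathcal K|$ of them, $U(p)$ meets every set of one common chain. These points form a $t$-system with pieces $U(p)\cap A_j$. Lemma 9 gives a batch $G$ that serves some number $s\ge1$ of them, where
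$$|G|\le|\mathcal K|\,r^{1+\beta}\,s/N. \tag{4}$$
Assign $G$ to each served point $p$, and delete $G$ from $U(p)$. Repeat until no point is active.

Whenever $p$ is served, the size of a nonempty set $U(p)\cap A$ is multiplied by at most $1-r^{-\beta}$, where $A$ is one of the at most $t|\mathcal K|$ sets in the chains. So $p$ is served at most $w=t|\mathcal K|(r^\beta\ln r+1)\le r^\gamma$ times, and the process terminates.

An inactive point stays inactive. The $i$th last point to become inactive is served only while $N\ge i$. Therefore the sum of $s/N$ over all iterations is at most $wH_r$. By (4), the batches have total size at most $|\mathcal K|r^{1+\beta}wH_r\le r^{1+\gamma}$.

**Lemma 10.** *For every $\gamma\in(0,1)$, there is a constant $T$ such that the following holds for every $M$ and all sufficiently large $r$. Let $P\subset W_R$ and $V\subset W_B$ have at most $r$ points each, with distinct horizontal projections in $V$. There are subsets of $V$, called blocks and batches, such that:*

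*(i) there are at most $M+1$ blocks, each of size at most $c_0r/M$;*

*(ii) each batch is entirely seen by some point of $P$, and the batches have total size at most $r^{1+\gamma}$;*

*(iii) for every $p\in P$, the points of $V$ seen by $p$ are covered by at most $T$ blocks and $r^\gamma$ batches.*

## 6 Near-linear algorithm

Fix $\varepsilon\in(0,1)$. Until Section 6.4, the input points lie within distance $\omega$ of $e$, the queries lie within distance $\omega$ of the origin, and the radius is 1. Among input points with the same horizontal projection, we keep only the lowest, as it is the closest to every query.

We choose the constants in the following order. Let $a=\lceil5/\varepsilon\rceil$ and $\gamma=\varepsilon/(6a+26)$, and take $T$ from Lemma 10. Choose a large integer $M$, and then a much larger integer $K$. Put $r=K^{3a+13}$, so that $r^\gamma=K^{\varepsilon/2}$.

### 6.1 Preprocessing

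Consider a node that stores a set $B$ of $n$ points. If $n<r$, the node is a leaf. Otherwise we compute a nonempty sample $S\subseteq B$ by Theorem 2. It has at most $K^2$ points.

**Lists and delegates.** Intersect the unit spheres around the points of $S$ with each other and with the four planes $x=\pm\omega$, $y=\pm\omega$. This gives at most $K^4$ circles. The open unit ball around a point $b\in B$ meets a circle in the empty set, the whole circle, or an open arc.

For each circle, sort the at most $2n$ endpoints of these arcs. Mark the first one and every $\lfloor n/K^a\rfloor$th one after it. If there are none, mark an arbitrary point. The marked points and the open arcs between them are the *cells* of the circle. There are at most $10K^a$ cells per circle.

The *list* of an open cell consists of the points $b\in B$ that have an arc endpoint in the cell. The list of a marked point is empty. Each list has size at most $n/K^a$, and all lists together have size at most $2K^4n$. A blue point that is not in the list of a cell is at distance less than 1 from all of the cell or from none of it.

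If a cell contains a point of $W_R$ that sees no point of $S$, we choose one such point as its *delegate*. This only requires intersecting a constant number of circular arcs. Let $P$ be the set of delegates. We have $|P|\le10K^{a+4}\le r$, and each delegate sees at most $n/K$ points of $B$.

**Blocks and batches.** Regard the delegates as coefficients and a blue point as three variables. By Theorem 1, the polynomials $F(p,\cdot)$ for $p\in P$ realize $O(K^{3a+12})\le r/2$ sign vectors. Group $B$ by sign vector. Split each group into *chunks* of size $\lceil2n/r\rceil\le3n/r$, allowing one smaller chunk per group. There are at most $r$ chunks. Let $V$ contain one point from each.

Apply Lemma 10 to $P$ and $V$. Its conclusion depends only on the 0/1 table that records which delegate sees which chunk. The table has constant size, so exhaustive search finds the blocks, the batches and the covers in (iii) in constant time. Replace each point of $V$ by its chunk. We obtain subsets of $B$ with the following properties.

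- There are at most $M+1$ blocks, each of size at most $3c_0n/M$.
- Each batch is seen entirely by a delegate, so it has size at most $n/K$. The batches have total size at most $3K^{\varepsilon/2}n$.
- For each delegate, we store at most $T$ blocks and $K^{\varepsilon/2}$ batches that cover the points it sees.

We recursively build one child for each nonempty list, block and batch. The work at the node itself is $O(n\log n)$.

### 6.2 Query

Let $q=(\pi,h)$ be the center of an open or closed unit query ball. At a leaf, we scan the stored points. At an internal node, we answer yes if the ball contains a point of $S$. Suppose that it does not.

Let $s\in S$ minimize $f_s(\pi)$. Every $b\in B$ in the query ball satisfies
$$f_b(\pi)<f_s(\pi). \tag{5}$$
Indeed, $f_b(\pi)<h\le f_s(\pi)$ for an open ball, and $f_b(\pi)\le h<f_s(\pi)$ for a closed ball.

For each horizontal axis, take the maximal segment in $Q$ through $\pi$, parallel to that axis, on which $f_s=\min_{s'\in S}f_{s'}$. The segment may be a single point. Lift the four endpoints to the graph of $f_s$, and call the resulting points *proxies*. They can be computed in constant time.

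Each proxy lies in $W_R$ and sees no point of $S$. It lies on the sphere around $s$, and also on another sample sphere or on one of the four planes. So it belongs to a cell, and that cell has a delegate. For each proxy, we recursively query the list of its cell and the blocks and batches stored with the delegate. We answer yes if any of these queries does.

A yes answer is clearly correct. Conversely, let $b\in B$ lie in the query ball. By (5) and Lemma 2, $f_b<f_s$ at one of the four endpoints, so the corresponding proxy sees $b$. Either $b$ is in the list of that proxy's cell, or the delegate sees $b$ as well. In both cases, $b$ belongs to a child that we query. Correctness follows by induction.

### 6.3 Analysis

Let $n_1,n_2,\dots$ be the sizes of the children of a node of size $n$. Summing over the lists, blocks and batches gives
$$\sum_i\Big(\frac{n_i}n\Big)^{1+\varepsilon}\le2K^{4-a\varepsilon}+(M+1)\Big(\frac{3c_0}M\Big)^{1+\varepsilon}+3K^{-\varepsilon/2}.$$
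The children visited by one query satisfy
$$\sum_{i\text{ visited}}\Big(\frac{n_i}n\Big)^{\varepsilon}\le4K^{-a\varepsilon}+4T\Big(\frac{3c_0}M\Big)^{\varepsilon}+4K^{-\varepsilon/2}.$$
Recall that $a\varepsilon\ge5$, and that $T$ and $c_0$ do not depend on $M$ or $K$. Choosing first $M$ and then $K$ large enough makes both sums at most $1/2$. By induction, the preprocessing time and space are $O(n^{1+\varepsilon})$, and the query time is $O(n^\varepsilon)$.

**Lemma 11.** *Given $n$ points within distance $\omega$ of $e$, we can build in $O(n^{1+\varepsilon})$ time a data structure that answers emptiness queries in $O(n^\varepsilon)$ time for open or closed unit balls centered within distance $\omega$ of the origin.*

### 6.4 Closest pairs and spanning trees

We now remove the restrictions on the positions. Scale the radius to 1. On each axis, sweep the sorted input coordinates and cover them greedily by disjoint intervals of length $\omega/4$. The products of these intervals partition the input into cubes. The points of a cube lie within distance $\omega/4$ of its center $c$.

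For each nonempty cube, choose a constant number of points on the unit sphere around $c$ so that every point of that sphere is within distance $\omega/4$ of one of them. For each chosen point $o$, build the structure of Lemma 11 for the points of the cube, in coordinates that place $o$ at the origin and $c$ at $e$.

Given a query $q$, binary searches find the $O(1)$ nonempty cubes with $\|q-c\|\le1+\omega/4$. No other cube is relevant. If one of them has $\|q-c\|<1-\omega/4$, the answer is yes. Otherwise, for each of these cubes, $q$ is within distance $\omega/2$ of a chosen point $o$, and we query the corresponding structure.

To find a BCP, process the red points in random order and maintain the smallest red–blue distance $\rho$ found so far. Initialize $\rho$ by scanning the blue points for the first red point. Keep the blue points in the data structure for radius $\rho$, and query it with the open ball around each new red point. If the ball is nonempty, find that point's nearest blue neighbor by a scan, update $\rho$, and rebuild. The $i$th red point strictly improves $\rho$ with probability at most $1/i$. So the expected number of rebuildings is $O(\log n)$.

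The directed Hausdorff distance is computed in the same way. We maintain the largest nearest-neighbor distance and update it when the closed query ball is empty. In both algorithms, radius zero needs only a dictionary. Finally, we apply Theorem 3 and absorb the logarithmic factors by decreasing $\varepsilon$.

**Theorem 4.** *Let $\varepsilon>0$ be fixed.*

*(i) Given $n$ points in $\mathbb R^3$ and a radius $\rho$, one can deterministically build in $O(n^{1+\varepsilon})$ time and space a data structure that decides in $O(n^\varepsilon)$ time whether an open or closed query ball of radius $\rho$ contains one of the points.*

*(ii) For inputs of $n$ points in $\mathbb R^3$, a bichromatic closest pair, a Euclidean minimum spanning tree, and the Hausdorff distance between two point sets can each be computed exactly in $O(n^{1+\varepsilon})$ expected time.*

## 7 Conclusion

The constants in Theorem 4 grow very quickly as $\varepsilon$ decreases, and we do not know whether $O(n\operatorname{polylog}n)$ time is possible. Lemma 4 relies on the balls having equal radii and on the dimension being three. Our proof therefore does not cover general nearest neighbor queries in $\mathbb R^3$ or spanning trees in $\mathbb R^4$.

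## Appendix A: Proof of Lemma 4

All sums range over the indices 1 and 3. Define
$$\alpha_1=\frac{X_{23}}{X_{13}},\quad\alpha_3=\frac{X_{12}}{X_{13}},\quad\beta_1=\frac{Y_{23}}{Y_{13}},\quad\beta_3=\frac{Y_{12}}{Y_{13}},\quad\sigma=X_{12}X_{23},\quad\tau=Y_{12}Y_{23},$$
and let
$$u=\sum_i\alpha_i(p_i-p_2),\qquad v=\sum_j\beta_j(b_j-b_2).$$
Each pair of weights sums to 1, and $x(u)=y(v)=0$. Hence $\langle u,v\rangle=z(u)z(v)$.

Let $D_{ij}=F_{ij}-F_{i2}-F_{2j}+F_{22}$. By (2),
$$\sum_i\alpha_iD_{ij}=-2\langle u,b_j-b_2\rangle,\qquad\sum_j\beta_jD_{ij}=-2\langle v,p_i-p_2\rangle, \tag{6}$$
$$R:=\sum_{i,j}\alpha_i\beta_jD_{ij}=-2z(u)z(v). \tag{7}$$

The two numbers $\langle u,b_j-b_2\rangle/Y_{j2}$ differ from $-y(u)$ and $y(u)$, respectively, by at most $3|z(u)|$. So for $\kappa\ge0$, if both are at most $\kappa$ or both are at least $-\kappa$, then
$$\|u\|\le4|z(u)|+\kappa. \tag{8}$$
The same statement holds for $v$ and the two numbers $\langle v,p_i-p_2\rangle/X_{i2}$.

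For any $b\in W_B$ and $p\in W_R$, expanding the squares gives
$$2\langle u,b-p_2\rangle=\Big(F(p_2,b)-\sum_i\alpha_iF(p_i,b)\Big)+\sum_i\alpha_i\|p_i-p_2\|^2, \tag{9}$$
$$2\langle v,p-b_2\rangle=\Big(F(p,b_2)-\sum_j\beta_jF(p,b_j)\Big)+\sum_j\beta_j\|b_j-b_2\|^2. \tag{10}$$
Since $\sum_i\alpha_iX_{i2}^2=\sigma$, the last sum in (9) lies in $[\sigma,9\sigma]$. Likewise, the last sum in (10) lies in $[\tau,9\tau]$. By (1), the left side of (9) is within $\|u\|/25$ of $2z(u)$, and the left side of (10) is within $\|v\|/25$ of $-2z(v)$.

**Part (i).** All four $D_{ij}$ are positive. By (6) and (8) with $\kappa=0$, we have $\|u\|\le4|z(u)|$.

Let $A=F_{22}-\sum_i\alpha_iF_{i2}$. The sign assumptions give $0\le F_{22}\le A\le R$. As $|z(v)|\le1/50$, equation (7) gives $R\le|z(u)|/25$. Now (9) with $b=b_2$ yields
$$\Big(2-\frac4{25}\Big)|z(u)|\le A+9\sigma\le\frac{|z(u)|}{25}+9\sigma.$$
Thus $|z(u)|\le5\sigma$. Symmetrically, (10) with $p=p_2$ yields $|z(v)|\le5\tau$. Therefore $F_{22}\le R\le50\sigma\tau$.

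**Part (ii).** Let $\Phi=\max(F_{31},0)$. Note that $\sigma\tau/(\alpha_3\beta_1)=X_{13}X_{23}Y_{12}Y_{13}$. Suppose, for a contradiction, that $\alpha_3\beta_1\Phi<\sigma\tau/5$. As $X_{13},Y_{13}\le1$, this implies
$$\alpha_3\Phi\le\sigma Y_{12},\qquad\beta_1\Phi\le\tau X_{23}.$$

We have $D_{31}\le\Phi$, and the other three $D_{ij}$ are negative. By (6), both numbers $\langle u,b_j-b_2\rangle/Y_{j2}$ are at least $-\sigma$, and both numbers $\langle v,p_i-p_2\rangle/X_{i2}$ are at least $-\tau$. So (8) gives
$$\|u\|\le4|z(u)|+\sigma,\qquad\|v\|\le4|z(v)|+\tau.$$

Apply (9) with $b=b_3$. The term in parentheses is positive, so
$$\sigma\le2z(u)+\frac{4|z(u)|+\sigma}{25}.$$
This forces $z(u)\ge4\sigma/9$. In the same way, (10) with $p=p_1$ forces $-z(v)\ge4\tau/9$. By (7), $R\ge32\sigma\tau/81$. On the other hand, $R\le\alpha_3\beta_1\Phi<\sigma\tau/5$, a contradiction. $\square$
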